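\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[top=1.4in, bottom=1.4in, left=1.2in, right=1.2in]{geometry}

\theoremstyle{definition} \newtheorem{definition}{Definition}[section]
\theoremstyle{definition} \newtheorem{remark}[definition]{Remark}
\theoremstyle{definition} \newtheorem{observation}[definition]{Observation}
\theoremstyle{plain} \newtheorem{theorem}[definition]{Theorem}
\theoremstyle{plain} \newtheorem{lemma}[definition]{Lemma}
\theoremstyle{plain} \newtheorem{corollary}[definition]{Corollary}

\newcommand{\fff}{\mathbb{F}}
\newcommand{\eee}{\mathrm e}
\newcommand{\wto}{\widetilde O}
\newcommand{\expv}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\MPJ}{\mathrm{MPJ}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\srank}{srank}
\DeclareMathOperator{\dist}{dist}

\title{Polynomial savings for multiparty pointer jumping\\ via Kronecker products}
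\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{multiparty pointer jumping}, $k$ players follow a path through a layered graph of width $n$ and must report the bit at its end. Every player misses one layer, and they speak once each, in the order of the layers. The problem is a standard candidate for strong lower bounds in the number-on-the-forehead model. For three players the best lower bound is $\Omega(\sqrt n)$. The best upper bound, $O(n\log\log n/\log n)$, was proved for permutations by Pudl\'ak, R\"odl and Sgall (1997) and in general by Brody and Sanchez (2015). It has remained open whether any fixed number of players can achieve cost $n^{1-\Omega(1)}$.

We show that three players can: we give a deterministic protocol of cost $O(n^{0.931})$. Additional players give further polynomial savings. The cost drops to $O(n^{0.905})$ for four players and to $O(n^{0.864})$ for a large enough constant number of players. The protocols are built on Kivva's method (MFCS'21) for bounding the rigidity of Kronecker products. We also prove that protocols of the type we construct have cost $\Omega(\sqrt n/k)$ for every $k$.

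The same upper bounds hold when the output is a vertex instead of a bit. For three players, the previous bound for that version was $O(n\log\log n)$.
\end{abstract}

\section{Introduction}

\subsection{Known bounds for pointer jumping}

In the number-on-the-forehead model of Chandra, Furst and Lipton~\cite{cfl}, the input has $k$ parts and the $j$-th of $k$ players sees all parts but the $j$-th. Strong lower bounds in this model imply circuit lower bounds. For instance, a function that needs $n^{\Omega(1)}$ communication for every polylogarithmic number of players lies outside $\mathrm{ACC}^0$~\cite{yao, hastad-goldmann, beigel-tarui}. For this conclusion it is enough to consider \emph{one-way} protocols, in which players $1,\dots,k$ write one message each on a blackboard, in this order, and the last message is the output. The following problem is a standard candidate for such a lower bound.

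\begin{definition}[Pointer jumping]
Let $k\ge 3$. The input of $\MPJ_k$ consists of an index $i_1\in[n]$, maps $f_2,\dots,f_{k-1}\colon[n]\to[n]$, and a string $x\in\{0,1\}^n$. Player~$1$ misses $i_1$, player $j$ misses $f_j$ for $2\le j\le k-1$, and player $k$ misses $x$. Let $i_j=f_j(i_{j-1})$ for $2\le j\le k-1$. The output is the bit $x_{i_{k-1}}$. We write $D(\MPJ_k)$ for the least worst-case number of bits written by a deterministic one-way protocol for this problem.
\end{definition}

Clearly $D(\MPJ_k)\le n+1$. Wigderson proved that $D(\MPJ_3)=\Omega(\sqrt n)$ (see~\cite{bhk}), and Viola and Wigderson~\cite{viola-wigderson} proved that $D(\MPJ_k)=\Omega(n^{1/(k-1)})$ for every fixed $k$. Linear lower bounds are known under various further restrictions on what the players see~\cite{djs, chakrabarti, brody-chakrabarti}.

Without such restrictions, linear lower bounds fail. Pudl\'ak, R\"odl and Sgall~\cite{prs} found a three-player protocol of cost $O(n\log\log n/\log n)$ for the case when $f_2$ is a permutation. Brody and Chakrabarti~\cite{brody-chakrabarti} gave the first sublinear protocols for arbitrary maps. Later, Brody and Sanchez~\cite{brody-sanchez} matched the bound for permutations.

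\begin{theorem}[Brody, Sanchez]\label{thm:bs}
$D(\MPJ_3)=O\left(\dfrac{n\log\log n}{\log n}\right)$.
\end{theorem}

All these protocols save less than a factor of $\log n$. To our knowledge, the possibility that $D(\MPJ_k)=n^{1-o(1)}$ has not been excluded for any fixed $k$.

\subsection{Our results: polynomial savings, more players}

We exclude this possibility for every $k\ge3$.

\begin{theorem}\label{thm:three}
$D(\MPJ_3)=O(n^{0.931})$.
\end{theorem}

Our construction can be iterated along the layers, and this lowers the exponent. Below, $H$ denotes the binary entropy function.

\begin{theorem}\label{thm:many}
We have $D(\MPJ_4)=O(n^{0.905})$, and $D(\MPJ_k)=O(n^{0.863+H(1/k)})$ for every fixed $k\ge 3$. Moreover, there is a constant $k_0$ such that $D(\MPJ_k)=O(n^{0.864})$ uniformly for all $k\ge k_0$.
\end{theorem}

In both theorems the maps $f_j$ are arbitrary. We do not determine the optimal exponents: for three players the answer now lies between $1/2$ and $0.931$.

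\subsection{The type of protocols}

Our protocols use only part of the power of the one-way model. The first $k-1$ players speak simultaneously, and their messages are linear in $x$ over $\fff_2$. The only information about the earlier layers that player $j<k$ uses is the current pointer $i_{j-1}$.

\begin{definition}[Subspace protocol]\label{def:subspace}
A \emph{subspace protocol} for $\MPJ_k$ specifies the following subspaces of $\fff_2^n$: a subspace $U_1$ that depends only on $f_2,\dots,f_{k-1}$, and, for $2\le j\le k-1$ and $i\in[n]$, a subspace $U_j(i)$ that depends only on $i$ and $f_{j+1},\dots,f_{k-1}$. For every input, the standard basis vector $e_{i_{k-1}}$ must satisfy
\begin{equation}\label{eq:span}
e_{i_{k-1}}\in U_1+U_2(i_1)+\dots+U_{k-1}(i_{k-2}).
\end{equation}
The \emph{cost} is $s_1+\dots+s_{k-1}$, where $s_j$ is the largest dimension that $U_j$ attains.
\end{definition}

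A subspace protocol of cost $s$ gives $D(\MPJ_k)\le s+1$. Indeed, fix in advance a basis of every subspace of $\fff_2^n$. Each player $j<k$ knows $x$ and the $j$-th subspace in Eq.~\eqref{eq:span}, and sends the inner products of $x$ with its basis vectors. Player $k$ knows all these subspaces, and recovers $\langle e_{i_{k-1}},x\rangle$ by linearity.

We prove Theorems~\ref{thm:three} and~\ref{thm:many} by constructing subspace protocols. For this class we also show that adding players cannot bring the exponent below $1/2$, as long as $k=n^{o(1)}$.

\begin{theorem}\label{thm:lower}
For all $n$ and $k\ge 3$, every subspace protocol for $\MPJ_k$ has cost at least $\frac12\left\lfloor \sqrt n/(2k)\right\rfloor$.
\end{theorem}

\subsection{Application of our results: non-Boolean pointer jumping}

In the non-Boolean problem $\widehat{\MPJ}_k$, the string $x$ is replaced by a map $f_k\colon[n]\to[n]$ and the output is $f_k(i_{k-1})$. Damm, Jukna and Sgall~\cite{djs} gave a three-player protocol of cost $O(n\log\log n)$. Brody and Sanchez~\cite{brody-sanchez} obtained cost $o(n)$ with four players. We are not aware of an earlier sublinear protocol for three players.

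\begin{corollary}\label{cor:nonboolean}
The bounds of Theorems~\ref{thm:three} and~\ref{thm:many} hold for $\widehat{\MPJ}_k$ as well. In particular, $D(\widehat{\MPJ}_3)=O(n^{0.931})$.
\end{corollary}

\subsection{Our approach}

A matrix is non-rigid, in the sense of Valiant~\cite{valiant}, if it is the sum of a low-rank matrix and a sparse matrix. The use of such decompositions in protocols goes back to~\cite{prs}: one player sends the low-rank part applied to $x$, and another sends the bits of $x$ that the sparse part reads. The difficulty is that the second player does not know the matrix.

Following work of Alman and Williams~\cite{alman-williams} and Alman~\cite{alman}, Kivva~\cite{kivva} proved non-rigidity of Kronecker products in two steps. First, each factor is written as a product of \emph{V-matrices}, which differ from the identity only in the last column, their transposes, and monomial matrices. Second, a Kronecker product of V-matrices becomes sparse once the few rows and columns with an atypical number of last symbols are removed.

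We apply these two steps to the matrix of the antipodal map of a cube, which is a Kronecker power of the $2\times2$ swap matrix. The conclusion is that, up to a low-rank matrix, the value stored at the antipode of a vertex $v$ can be read from the vertices close to $v$. One can also derive this from the polynomial method, as used by Dvir and Edelman~\cite{dvir-edelman}. Low-degree polynomials are also behind the protocols of~\cite{bgkl, ambainis-lokam}, which give a polynomial saving when the pointer map is a translation of $\fff_2^t$.

Two further steps lead to our results. The first reduces an \emph{arbitrary} map $f$ to antipodal maps. We place each pointer $i\mapsto f(i)$ on its own pair of vertices of a larger cube, one vertex for $f(i)$ and one for $i$, at a prescribed distance from each other. The two vertices are antipodal in the subcube they span. The placement depends on $f$, but the vertices are taken from lists fixed in advance, so a player who misses $f$ can cover all possibilities. Grouping pairs by the subcube they span is an idea from the decomposition of dense graphs into induced matchings by Alon, Moitra and Sudakov~\cite{ams}; such decompositions were used for broadcasting with side information in~\cite{std}. The lists are a variant of Pinsker's concentrators~\cite{pinsker}.

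The second step is the iteration. The low-rank part produced by one layer splits into small blocks. When the preceding layer is processed, these blocks take the place of the bits of $x$. Thus the next player has less to send and can afford a larger neighborhood, which in turn lowers the rank further.

Section~\ref{sec:tail} collects the probabilistic estimates. In Section~\ref{sec:strategy} we show how to remove one layer. We treat three players in Section~\ref{sec:three} and more players in Section~\ref{sec:many}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}. The routine proof of Lemma~\ref{lem:lists} is in Appendix~\ref{sec:lists}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$. All matrices and subspaces are over $\fff_2$, and $Y_i$ is the $i$-th row of a matrix $Y$. For binary strings, $|a|$ is the Hamming weight and $\dist(a,b)$ is the Hamming distance. We let $H(p)=-p\log_2p-(1-p)\log_2(1-p)$. The notation $\wto(\cdot)$ hides factors polylogarithmic in $n$.

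\section{Tail bounds}\label{sec:tail}

We need three standard estimates.

\begin{lemma}\label{lem:entropy}
For $0\le p\le 1/2$ we have $\sum_{j\le pt}\binom tj\le 2^{H(p)t}$. If $pt$ is an integer, then $\binom t{pt}\ge 2^{H(p)t}/(t+1)$.
\end{lemma}

\begin{theorem}[Hoeffding inequality]\label{thm:hoeffding}
If $X$ is the average of $n$ independent $\{0,1\}$-valued random variables and $\eta>0$, then $\prob[X\ge \expv X+\eta]\le \exp(-2\eta^2n)$.
\end{theorem}

\begin{lemma}\label{lem:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,b]$, and let $\expv X\le\mu$. Then $\prob[X\ge 2\mu+b\lambda]\le \eee^{-\lambda}$ for all $\lambda>0$.
\end{lemma}
\begin{proof}
Since $\eee^y\le 1+2y$ on $[0,1]$, independence gives $\expv\, \eee^{X/b}\le \eee^{2\mu/b}$. Apply Markov's inequality.
\end{proof}

The next lemma says that random lists satisfy Hall's condition inside each member of a given family of sets. For lists $\Gamma(a)$ and a set $S$, we write $\Gamma(S)=\bigcup_{a\in S}\Gamma(a)$.

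\begin{lemma}\label{lem:lists}
Let $n\ge2$ and $1\le\Delta\le n$. Let $\mathcal N$ be a family of at most $n$ subsets of a finite set $Q$, each of size $\Delta$. Let $\mathcal A$ be a set of size at most $n$. For each $a\in \mathcal A$, independently, let $\Gamma(a)$ consist of $\lceil 10(|Q|/\Delta)\ln n\rceil$ independent uniform samples from $Q$. Then, with probability at least $6/7$,
\[
|\Gamma(S)\cap N|\ge |S|\qquad\text{for all } N\in\mathcal N \text{ and all } S\subseteq \mathcal A \text{ with } |S|\le\Delta/2 .
\]
\end{lemma}
\begin{proof}
Deferred to Appendix~\ref{sec:lists}.
\end{proof}

\section{A strategy for upper bounds on pointer jumping}\label{sec:strategy}

\subsection{Expressing the antipodal map through V-matrices}

For $v\in\{0,1\}^w$, let $\bar v$ be the complementary string. Let $A_w$ be the $2^w\times2^w$ matrix with $A_w(v,u)=1$ if $u=\bar v$, and $A_w(v,u)=0$ otherwise. Then $A_w=A_1^{\otimes w}$. Consider the V-matrix
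\[
V=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]

\begin{observation}\label{obs:factor}
Over $\fff_2$ we have $A_1=V^T\cdot V\cdot V^T$ and $V^T\cdot V^T=I$.
\end{observation}

In~\cite{kivva}, every factor of such a product is made sparse separately. Here the two outer factors are inverse to each other, so only the middle one has to be changed.

\begin{lemma}\label{lem:antipodal}
Let $w\ge1$ and let $d\in[0,w]$ be a real number. Then $A_w=L+S$, where $S(v,u)=0$ whenever $\dist(u,v)>d$, and
\[
\rank L\le 2\cdot 2^{H\left(\frac12-\frac d{2w}\right)w}.
\]
\end{lemma}
\begin{proof}
Write $V=I+N$. For $J\subseteq[w]$, let $N_J$ be the Kronecker product with factor $N$ in the positions in $J$ and factor $I$ elsewhere. Then
\[
V^{\otimes w}=L_0+S_0,\qquad\text{where}\quad L_0=\sum_{|J|>d}N_J\quad\text{and}\quad S_0=\sum_{|J|\le d}N_J .
\]
If $N_J(a,b)\ne0$, then $|b|-|a|=|J|$. So every non-zero entry of $L_0$ lies in a row $a$ with $|a|<(w-d)/2$ or in a column $b$ with $|b|>(w+d)/2$. Counting these rows and columns by Lemma~\ref{lem:entropy}, we see that $\rank L_0$ satisfies the stated bound.

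Let $T=(V^T)^{\otimes w}$, $L=TL_0T$ and $S=TS_0T$. By Observation~\ref{obs:factor}, $A_w=L+S$. By the same observation, $TN_JT$ is a Kronecker product with factor $I$ in every position outside $J$. Hence its $(v,u)$ entry vanishes unless $u$ and $v$ agree outside $J$. This gives the claim about $S$.
\end{proof}

\subsection{Removing one layer}

We process the layers from the last to the first. At each stage we hold an $n\times n$ matrix $Y$. Its row $Y_i$ is the linear function of $x$ that is still to be transmitted if the current pointer is $i$. Progress is measured by the following refinement of rank.

\begin{definition}[Split rank]
Let $Y\in\fff_2^{n\times n}$. Consider partitions of $[n]$ into \emph{blocks} $B$ such that the rows $Y_i$, $i\in B$, span a space of dimension $r_B\le n^{1/4}$. The \emph{split rank} $\srank(Y)$ is the minimum of $\sum_B r_B$ over all such partitions.
\end{definition}

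Note that $\rank Y\le\srank(Y)\le n$. Let $\kappa=1+H(2/5)=1.97095\ldots$, and for $0\le\delta\le2/5$ define
\begin{equation}\label{eq:gh}
g(\delta)=\frac{2}{5\kappa}\left(1-H\left(\frac12-\frac{5\delta}4\right)\right),
\qquad
h(\delta)=\frac{H(2/5)-H(\delta)}{\kappa}.
\end{equation}
We have $g(0)=h(2/5)=0$. Also, $0\le g<0.21$ and $0\le h<0.5$ on the whole interval.

In the next lemma it is essential that the subspaces are chosen before the map $f$.

\begin{lemma}\label{lem:layer}
Let $0\le\delta\le2/5$, and let $Y\in\fff_2^{n\times n}$ satisfy $\srank(Y)\le m$. Then there exist subspaces $U(1),\dots,U(n)$ of $\fff_2^n$ with
\begin{equation}\label{eq:dimU}
\dim U(i)=\wto\left(m\cdot n^{-h(\delta)}+n^{1/4}\right)
\end{equation}
that have the following property. For every $f\colon[n]\to[n]$ there is a matrix $Y'\in\fff_2^{n\times n}$ such that
\[
\srank(Y')=O\left(n^{1-g(\delta)}\right)\qquad\text{and}\qquad Y_{f(i)}-Y'_i\in U(i)\quad\text{for all } i\in[n].
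\]
\end{lemma}
\begin{proof}
For bounded $n$ we can take $U(i)=\fff_2^n$ and $Y'=0$, so assume that $n$ is large. For a positive multiple $t$ of $5$, set
\[
w=\frac{2t}5,\qquad \Delta=\binom tw,\qquad \tau=\left\lfloor\frac\Delta2\right\rfloor,\qquad Q=\{0,1\}^t .
\]
Fix the least such $t$ with $n\le 2^{t-1}\tau$. Increasing $t$ by $5$ multiplies $2^{t-1}\tau$ by a bounded factor. Together with Lemma~\ref{lem:entropy}, this gives
\begin{equation}\label{eq:params}
2^t\Delta=\Theta(n)\qquad\text{and}\qquad n\le 2^{\kappa t}=O(n\log n).
\end{equation}
In particular, $\Delta\le 2^t\le n^{0.51}$ and $2^w\le n^{1/4}$. Fix a partition of $[n]$ into blocks $B$ with $r_B\le n^{1/4}$ and $\sum_Br_B\le m$.

\medskip
\noindent\emph{The subspaces.}
Give each block $B$ a list $\Gamma_1(B)$ of $D_1=\lceil10\ln n\rceil$ random vertices of $Q$. Give each $i\in[n]$ a list $\Gamma_2(i)$ of $D_2=\lceil10(2^t/\Delta)\ln n\rceil$ random vertices of $Q$. All choices are uniform and independent. We apply Lemma~\ref{lem:lists} to $\Gamma_1$ with the family $\{Q\}$, and to $\Gamma_2$ with the family of all Hamming spheres of radius $w$. Thus each of the following holds with probability at least $6/7$.
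\begin{enumerate}
\item[(a)] The lists of any $s$ distinct blocks together contain at least $\min(s,2^{t-1})$ vertices.
\item[(b)] For every $u\in Q$ and every $R\subseteq[n]$ with $|R|\le\tau$, the set $\Gamma_2(R)$ contains at least $|R|$ vertices at distance exactly $w$ from $u$.
\end{enumerate}
Let $E(i)$ be the set of vertices within distance $\delta t$ of some vertex of $\Gamma_2(i)$. Define $U(i)$ to be the span of the rows of $Y$ in all blocks $B$ for which $\Gamma_1(B)\cap E(i)\neq\emptyset$.

Condition on $\Gamma_2$ and fix $i$. By Lemma~\ref{lem:entropy}, $|E(i)|\le D_22^{H(\delta)t}$. So the blocks contribute to $U(i)$ independently, each with probability at most
\[
p=\frac{D_1D_2\,2^{H(\delta)t}}{2^t}=\wto\left(\frac{2^{H(\delta)t}}{\Delta}\right)=\wto\left(2^{-\kappa h(\delta)t}\right)=\wto\left(n^{-h(\delta)}\right).
\]
The dimension of $U(i)$ is at most the sum of $r_B$ over the contributing blocks. By Lemma~\ref{lem:chernoff} and a union bound over $i$, with probability at least $3/4$ we have
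\begin{enumerate}
\item[(c)] $\dim U(i)\le 2pm+n^{1/4}\ln(4n)$ for all $i\in[n]$.
\end{enumerate}
Since $\frac17+\frac17+\frac14<1$, we can fix lists that satisfy (a), (b) and (c). This proves Eq.~\eqref{eq:dimU}.

\medskip
\noindent\emph{Placing the pointers.}
Now let $f$ be given, and let $B(i)$ be the block that contains $f(i)$. Call a block \emph{heavy} if it equals $B(i)$ for more than $\tau$ indices $i$. There are at most $n/\tau\le2^{t-1}$ heavy blocks. Call an index $i$ \emph{light} if $B(i)$ is not heavy.

Let $R$ be a set of light indices, and let $s$ be the number of distinct blocks $B(i)$, $i\in R$. Then $|R|\le\tau s$, and also $|R|\le n\le\tau2^{t-1}$. So, by (a),
\[
|R|\le\tau\cdot\Big|\bigcup_{i\in R}\Gamma_1(B(i))\Big| .
\]
Apply Hall's theorem with $\tau$ copies of each vertex of $Q$. We obtain a vertex $u(i)\in\Gamma_1(B(i))$ for each light $i$, such that no vertex is used more than $\tau$ times.

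Next, fix $u\in Q$ and consider the at most $\tau$ light indices with $u(i)=u$. By (b) and Hall's theorem, they can be given distinct vertices $v(i)\in\Gamma_2(i)$ at distance $w$ from $u$. Do this for all $u$. Then the pairs $(u(i),v(i))$ of the light indices are all distinct, and
\begin{equation}\label{eq:placement}
u(i)\in\Gamma_1(B(i)),\qquad v(i)\in\Gamma_2(i),\qquad \dist(u(i),v(i))=w .
\end{equation}

\medskip
\noindent\emph{The matrix $Y'$.}
If $i$ is not light, set $Y'_i=Y_{f(i)}$.

For a light $i$, let $C(i)$ be the unique $w$-dimensional subcube of $Q$ that contains $u(i)$ and $v(i)$. These two vertices are antipodal in $C(i)$. Hence $C(i)$ and $u(i)$ determine $v(i)$, and therefore determine $i$. For each $w$-dimensional subcube $C$ we can thus define a matrix $Z^C$, with rows indexed by $u\in C$, by
\[
Z^C_u=\begin{cases}Y_{f(i)}&\text{if } C(i)=C \text{ and } u(i)=u \text{ for some light } i,\\ 0&\text{otherwise.}\end{cases}
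\]
Identify $C$ with $\{0,1\}^w$ through its free coordinates; this preserves distances. Let $A_w=L+S$ be the decomposition from Lemma~\ref{lem:antipodal} with $d=\delta t$. For a light $i$ and $C=C(i)$,
\[
Y_{f(i)}=Z^C_{u(i)}=\left(A_wZ^C\right)_{v(i)}=\left(LZ^C\right)_{v(i)}+\left(SZ^C\right)_{v(i)} .
\]
We set $Y'_i=\left(LZ^C\right)_{v(i)}$.

The difference $Y_{f(i)}-Y'_i=(SZ^C)_{v(i)}$ is a sum of rows $Z^C_u$ with $\dist(u,v(i))\le\delta t$. Every such $u$ lies in $E(i)$, because $v(i)\in\Gamma_2(i)$. If $Z^C_u\neq0$, then $Z^C_u=Y_{f(i')}$ for a light $i'$ with $u(i')=u$. By Eq.~\eqref{eq:placement}, $u\in\Gamma_1(B(i'))\cap E(i)$, so all rows of the block $B(i')$ lie in $U(i)$. In particular, $Z^C_u\in U(i)$. Therefore $Y_{f(i)}-Y'_i\in U(i)$.

\medskip
\noindent\emph{The split rank of $Y'$.}
Group the light indices by $C(i)$, and the other indices by $B(i)$. A group of the first kind has at most $2^w\le n^{1/4}$ rows, and its rank is at most $\rank L$. There are at most $2^{t-w}\Delta$ such groups. A group of the second kind consists of rows of $Y$ from a single block, so its rank is at most $n^{1/4}$. By Lemma~\ref{lem:antipodal} and Eq.~\eqref{eq:params},
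\begin{align*}
\srank(Y')&\le 2^{t-w}\Delta\cdot2\cdot2^{H(1/2-5\delta/4)w}+2^{t-1}n^{1/4}\\
&\le 2\cdot 2^t\Delta\cdot2^{-\kappa g(\delta)t}+n^{0.76}=O\left(n^{1-g(\delta)}\right).
\end{align*}
In the last step we used $g(\delta)<0.21$.
\end{proof}

\section{Pointer jumping with three players}\label{sec:three}

For three players, one application of Lemma~\ref{lem:layer} is enough. Here and in the next section we use the following values, computed from Eq.~\eqref{eq:gh}. Each is accurate to within $10^{-5}$.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
\delta&0.232&0.264&0.288&0.304\\ \hline
\kappa g(\delta)&0.10341&0.13692&0.16630&0.18826\\
\kappa h(\delta)&0.18947&0.13823&0.10483&0.08482
\end{array}
\end{equation}

\begin{theorem}\label{thm:three-subspace}
There is a subspace protocol for $\MPJ_3$ of cost $\wto(n^{0.9306})$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:layer} to the identity matrix $Y=I_n$, with $m=n$ and $\delta=0.264$. Let $U_2(i)=U(i)$; these subspaces do not depend on $f_2$. Let $U_1$ be the row space of the matrix $Y'$ that the lemma provides for $f=f_2$. Then
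\[
e_{f_2(i_1)}=Y'_{i_1}+\left(Y_{f_2(i_1)}-Y'_{i_1}\right)\in U_1+U_2(i_1).
\]
The cost is $\wto(n^{1-g(\delta)}+n^{1-h(\delta)})$. By Eq.~\eqref{eq:table}, both $g(\delta)$ and $h(\delta)$ exceed $0.1369/\kappa>0.0694$.
\end{proof}

Theorem~\ref{thm:three} follows.

\section{Bounds for more players}\label{sec:many}

With more layers we apply Lemma~\ref{lem:layer} repeatedly, with a different radius each time.

\begin{theorem}\label{thm:iterate}
Fix $k\ge3$ and $\delta_0,\dots,\delta_{k-1}\in[0,2/5]$ with $\delta_0=0$ and $\delta_{k-1}=2/5$. Then $\MPJ_k$ has a subspace protocol of cost $\wto(n^{1-c})$, where
\[
c=\min_{1\le\ell\le k-1}\big(g(\delta_{\ell-1})+h(\delta_\ell)\big).
\]
\end{theorem}
\begin{proof}
Fix in advance the subspaces given by Lemma~\ref{lem:layer} for every pair $(Y,\delta)$, with $m=\srank(Y)$, and the matrix $Y'$ for every triple $(Y,\delta,f)$.

Let $Y^{(k-1)}=I_n$. For $j=k-1,k-2,\dots,2$, let $U_j(\cdot)$ be the subspaces for $(Y^{(j)},\delta_{k-j})$, and let $Y^{(j-1)}$ be the matrix for $(Y^{(j)},\delta_{k-j},f_j)$. Let $U_1$ be the row space of $Y^{(1)}$. By induction, $Y^{(j)}$ depends only on $f_{j+1},\dots,f_{k-1}$. So the subspaces depend only on what Definition~\ref{def:subspace} allows. Moreover,
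\[
e_{i_{k-1}}=Y^{(k-1)}_{i_{k-1}}=Y^{(1)}_{i_1}+\sum_{j=2}^{k-1}\left(Y^{(j)}_{f_j(i_{j-1})}-Y^{(j-1)}_{i_{j-1}}\right)\in U_1+\sum_{j=2}^{k-1}U_j(i_{j-1}).
\]

It remains to bound the cost. For $1\le\ell\le k-1$ we have
\[
\srank\big(Y^{(k-\ell)}\big)=O\big(n^{1-g(\delta_{\ell-1})}\big).
\]
For $\ell=1$ this holds because $g(0)=0$, and for $\ell>1$ it is part of Lemma~\ref{lem:layer}. Since $g+h<3/4$, Eq.~\eqref{eq:dimU} gives
\[
s_{k-\ell}=\wto\big(n^{1-g(\delta_{\ell-1})-h(\delta_\ell)}\big)\qquad\text{for } 1\le \ell\le k-2 .
\]
The same bound holds for $\ell=k-1$, because $\dim U_1\le\srank(Y^{(1)})$ and $h(2/5)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
For $k=4$, take $\delta_1=0.232$ and $\delta_2=0.304$. By Eq.~\eqref{eq:table}, each of the numbers $h(\delta_1)$, $g(\delta_1)+h(\delta_2)$ and $g(\delta_2)$ exceeds $0.1882/\kappa>0.0954$. So the cost is $\wto(n^{0.9046})$.

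For general $k$, consider $\varphi=\kappa\cdot(g+h)$. This function is convex, since $H$ is concave. By Eq.~\eqref{eq:table}, $\varphi(0.288)>0.2711$, and
\[
\varphi'(0.288)=\frac12\log_2\frac{0.86}{0.14}-\log_2\frac{0.712}{0.288}\in(0,\,0.0037).
\]
Therefore, on $[0,2/5]$,
\[
\varphi>0.2711-0.288\cdot0.0037>0.27003>0.137\kappa .
\]
Take $\delta_\ell=\ell\theta$, where $\theta=2/(5(k-1))\le1/k$. By concavity, $H(\delta_\ell)-H(\delta_{\ell-1})\le H(\theta)\le H(1/k)$. Hence
\[
g(\delta_{\ell-1})+h(\delta_\ell)\ge g(\delta_{\ell-1})+h(\delta_{\ell-1})-H(1/k)>0.137-H(1/k).
\]
The inequality is strict, so Theorem~\ref{thm:iterate} gives cost $O(n^{0.863+H(1/k)})$.

Finally, fix $k_0$ with $H(1/k_0)\le0.001$, and let $k>k_0$. Treat $f_{k-k_0+2}\circ\dots\circ f_2$ as a single layer, missed by player $2$, and let players $3,\dots,k-k_0+2$ use the zero subspace. The remaining players run the protocol for $k_0$ players.
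\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonboolean}]
Write $f_k$ as $\lceil\log_2n\rceil$ strings in $\{0,1\}^n$, one for each binary digit of its values, and run the protocol on all of them in parallel. This multiplies the cost by $O(\log n)$. The exponents obtained above are strictly smaller than those stated in Theorems~\ref{thm:three} and~\ref{thm:many}, so the stated bounds still hold.
\end{proof}

\section{A lower bound for subspace protocols}\label{sec:lower}

We restrict the last pointer to about $\sqrt n/k$ values. Then there are too few subspaces for the first player to choose one that suits a random layer.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor\sqrt n/(2k)\rfloor$; we may assume that $m\ge1$. We consider only inputs in which $f_{k-1}$ takes values in $[m]$. Replace every subspace of the protocol by its projection to the first $m$ coordinates. This does not increase dimensions, and Eq.~\eqref{eq:span} now holds in $\fff_2^m$.

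Let $R_{k-1}=[m]$, and let $R_j=[n]$ for $1\le j\le k-2$. We choose maps $f_j\colon[n]\to R_j$ in the order $j=k-1,\dots,2$.

Suppose that $f_{j+1},\dots,f_{k-1}$ have been chosen, where $1\le j\le k-1$. For $v\in R_j$, consider the path $v_j=v$, $v_{j+1}=f_{j+1}(v_j)$, and so on. Define
\[
z_j(v)=v_{k-1}\in[m]\qquad\text{and}\qquad T_j(v)=\sum_{\ell=j+1}^{k-1}U_\ell(v_{\ell-1}).
\]
Both are determined by the maps already chosen. We say that a subspace $W\subseteq\fff_2^m$ \emph{serves} $v\in R_j$ if $e_{z_j(v)}\in W+T_j(v)$. Let $\mu_j(r)$ be the largest fraction of $R_j$ served by one subspace of dimension at most $r$. Since $T_{k-1}(v)=0$, and a subspace of dimension $r$ contains at most $r$ standard basis vectors,
\begin{equation}\label{eq:base}
\mu_{k-1}(r)\le r/m .
\end{equation}

We claim that for $j\ge2$ one can choose $f_j$ so that
\begin{equation}\label{eq:step}
\mu_{j-1}(r)\le\mu_j(r+s_j)+m/\sqrt n\qquad\text{for all } r\ge0 .
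\end{equation}
Let the values $f_j(i)\in R_j$ be uniform and independent, and fix a subspace $W$. Then $W$ serves $i\in R_{j-1}$ exactly when $W+U_j(i)$ serves $f_j(i)\in R_j$. The subspace $U_j(i)$ does not depend on $f_j$. So these $n$ events are independent, and each has probability at most $\mu_j(\dim W+s_j)$. By Theorem~\ref{thm:hoeffding}, the fraction of $R_{j-1}$ served by $W$ exceeds $\mu_j(\dim W+s_j)+m/\sqrt n$ with probability at most $\eee^{-2m^2}$. The space $\fff_2^m$ has at most $2^{m^2}<\eee^{2m^2}$ subspaces, so a union bound proves the claim.

Once all the maps are chosen, Eq.~\eqref{eq:span} says that $U_1$ serves every element of $R_1$. By Eq.~\eqref{eq:step} and Eq.~\eqref{eq:base},
\[
1=\mu_1(s_1)\le\frac{s_1+\dots+s_{k-1}}m+\frac{(k-2)m}{\sqrt n}\le\frac{s_1+\dots+s_{k-1}}m+\frac12 .
\]
Thus the cost is at least $m/2$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:lower} does not apply to general one-way protocols. Whether a constant number of players can achieve cost $n^{1/2-\Omega(1)}$ remains open.
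\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:lists}}\label{sec:lists}

\begin{proof}
Let $D=\lceil10(|Q|/\Delta)\ln n\rceil$. Suppose that the conclusion fails for some $N\in\mathcal N$ and some $S$ of size $s$, where $1\le s\le\Delta/2$. Then $\Gamma(S)\cap N\subseteq T$ for some $T\subseteq N$ of size $s-1$.

Fix such a triple $(N,S,T)$. The inclusion means that all $sD$ samples drawn for $S$ avoid $N\setminus T$, which has at least $\Delta/2$ elements. This happens with probability at most
\[
\left(1-\frac{\Delta}{2|Q|}\right)^{sD}\le\exp\left(-\frac{sD\Delta}{2|Q|}\right)\le n^{-5s}.
\]
For each $s$ there are at most $n\cdot n^s\cdot n^{s-1}=n^{2s}$ triples. Hence the failure probability is at most $\sum_{s\ge1}n^{-3s}\le1/7$.
\end{proof}

\end{document}
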